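\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\U}{\mathcal U}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\dist}{\operatorname{dist}}

\title{Dynamic Delaunay triangulations in every fixed dimension.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We maintain the Delaunay triangulation of $n$ points in $\R^d$, for any fixed $d$, under arbitrary insertions and deletions. Let $k$ be the number of simplices that an update creates and destroys. An insertion takes $O(\log n+k)$ time, which is optimal. A deletion takes $O(\log n+k\log k)$ time, or $O(\log n+k)$ in the plane. These bounds are amortized and expected, where the expectation is only over the random choices of the algorithm. A deterministic version has $\log^2 n$ in place of $\log n$. For $d\ge3$, earlier methods either assume that the updates are random or may spend $n^{\Omega(1)}$ time on an update that changes a constant number of simplices.

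The proof has two parts. First, we show that a constant number of Delaunay balls cover each Voronoi cell, and that they can be maintained in constant time per changed simplex. Second, we show that a quadtree-like structure can find the \emph{exact} nearest neighbor of some point close to the query. All results hold for arbitrary real coordinates on a real RAM without rounding.
\end{abstract}

\section{Introduction}

The Delaunay triangulation of a finite set $P\subset\R^d$ consists of the simplices on $P$ whose open circumscribed balls contain no point of $P$. It is a basic tool in mesh generation, interpolation and surface reconstruction; see the book by Cheng, Dey and Shewchuk~\cite{CDS12}. It is usually built one point at a time, by the method of Bowyer~\cite{Bow81} and Watson~\cite{Wat81}: remove the simplices whose balls contain the new point $p$, and join $p$ to the boundary of the hole. If $k$ simplices change, this takes $O(k)$ time as soon as \emph{one} simplex of the hole is known. Finding that simplex is the only step that is not local.

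\paragraph*{Quadtrees and Dynamic Delaunay Triangulations}

In the plane, compressed quadtrees and Delaunay triangulations can be converted into each other in linear time~\cite{LM12}. Van der Hoog, Khramtcova and L\"offler~\cite{HKL18} study how to update a smooth quadtree with one search followed by constant work, and they name dynamic Delaunay triangulations as an application. This leads to a natural question. Can the Delaunay triangulation itself be updated, in every dimension, with one logarithmic search and constant work per change?

Classical algorithms based on the history of the construction are efficient when the order of the updates is random~\cite{DMT92,CMS93}. They give no such guarantee for other orders. For arbitrary updates in the plane, dynamic point location~\cite{Nek21} gives $O(k\log n)$ time, and dynamic three-dimensional convex hulls~\cite{Cha10} give $O(k+\operatorname{polylog}n)$.

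For $d\ge3$, the best bound that we know of comes from the dynamic halfspace structures of Agarwal and Matou\v sek~\cite{AM95}, applied to the points lifted to $\R^{d+1}$. With query and update time balanced, the search costs
\[
O\big(n^{1-2/(\lceil d/2\rceil+1)+\varepsilon}\big)
\]
per update. Already in three dimensions this is $O(n^{1/3+\varepsilon})$, even if $k$ is constant.

A quadtree finds an approximate nearest neighbor of $p$ in logarithmic time, but two obstacles remain. An approximate nearest neighbor need not be a vertex of the hole. The exact nearest neighbor is such a vertex, but it may be incident to many simplices, of which only a few belong to the hole.

\paragraph*{Contribution}

We reduce the cost of the search to $O(\log n)$ in every fixed dimension. A \emph{conflict query} asks for a Delaunay simplex whose ball contains a given point.

\begin{theorem}\label{thm:main}
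Fix $d\ge2$. On a real RAM without rounding, the Delaunay triangulation of $n$ points in general position in $\R^d$ can be maintained as follows, where $k$ is the number of simplices that an update creates and destroys.
\begin{enumerate}
\item[(a)] With randomization, an insertion takes $O(\log n+k)$ and a deletion takes $O(\log n+k\log k)$ expected amortized time. A conflict query takes $O(\log n)$ expected time. The expected space, apart from the triangulation, is $O(n)$.
\item[(b)] Deterministically, an insertion takes $O(\log^2n+k)$ and a deletion takes $O(\log^2n+k\log k)$ amortized time. A conflict query takes $O(\log n)$ worst-case time. The space, apart from the triangulation, is $O(n\log n)$.
\end{enumerate}
For $d=2$ the terms $k\log k$ can be replaced by $k$.
\end{theorem}

In (a), the operations must not depend on the random choices. They may depend on the triangulation, since it is determined by the points. The insertion bound in (a) is optimal (Theorem~\ref{thm:lower}). We do not know whether the deletion bound is optimal for $d\ge3$. Its factor $\log k$ comes only from the known algorithm for filling the hole that a deleted vertex leaves.

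In the first half of the paper (Sections~\ref{sec:static} and~\ref{sec:dynamic}) we deal with vertices of high degree. We select a constant number of simplices at every vertex, its \emph{guards}. In Section~\ref{sec:static} we show that the guards either contain a conflict or lead to a closer vertex. In Section~\ref{sec:dynamic} we repair all guards in $O(k)$ time per update.

In the second half (Sections~\ref{sec:tree}--\ref{sec:walk}) we find a vertex to start from. The guards tolerate an error in the \emph{query}: it suffices to know the exact nearest neighbor of some point close to $p$. Section~\ref{sec:tree} describes a balanced variant of the compressed quadtree, and Section~\ref{sec:probes} uses it to find such a neighbor. This gives part (b). In Section~\ref{sec:walk} we store only a random sample in the tree and walk the remaining way along guards, which gives part (a).

\paragraph*{Implications}

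A Delaunay triangulation can now be built in any order, including an order that is revealed online, in $O(n\log n)$ expected time plus the total number of simplices created. The natural neighbors of a query point can be listed in output-sensitive time. We discuss these and other consequences in Section~\ref{sec:applications}. Appendix~\ref{sec:credit} identifies the earlier ideas on which the proof builds.

\section{Preliminaries.}\label{sec:prelim}

The dimension $d\ge2$ is fixed, and all constants may depend on it. We make no attempt to keep them small. Our real RAM has the four arithmetic operations and comparisons. It cannot round a real number or use one as an address. We write $|x|$ for the Euclidean norm, $\|x\|_1$ and $\|x\|_\infty$ for the other two usual norms, and $B(x,r)$ for the closed Euclidean ball.

The points of $P$ are called \textbf{sites}. We assume that there are always at least $d+1$ sites and that they are in \textbf{general position}: no $d+1$ lie on a hyperplane, and no $d+2$ lie on a sphere.

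\begin{definition}[Delaunay triangulation]
A \textbf{finite simplex} is a set $\sigma$ of $d+1$ sites whose open circumscribed ball $B_\sigma$ contains no site. An \textbf{infinite simplex} $\sigma$ consists of a facet of the convex hull and a symbolic vertex $\infty$; its ball $B_\sigma$ is the open halfspace beyond that facet. The \textbf{Delaunay triangulation} $\D(P)$ is the set of all these simplices. Two simplices are \textbf{adjacent} if they share $d$ vertices.
\end{definition}

Every simplex stores its vertices and its $d+1$ adjacent simplices.

\begin{definition}[Conflict, structural change]
A simplex $\sigma$ \textbf{conflicts} with a point $p$ if $p\in B_\sigma$. The \textbf{structural change} $k$ of an update is the number of simplices it creates plus the number it destroys.
\end{definition}

\subsection{Operations and queries}

It is well known that the simplices of $\D(P)$ that conflict with a point $p\notin P$ form a nonempty set, connected under adjacency. Inserting $p$ destroys exactly these simplices and creates exactly the simplices of $\D(P\cup\{p\})$ with vertex $p$. A deletion does the reverse. We use the following known results.

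\begin{lemma}\label{lem:repair}
Given one simplex that conflicts with $p$, the point $p$ can be inserted into $\D(P)$ in $O(k)$ time~\cite{Bow81,Wat81}. Given one simplex with vertex $p$, the site $p$ can be deleted in $O(k\log k)$ time~\cite{Sei86,Dev02}, and in $O(k)$ time if $d=2$~\cite{AGSS89}. These bounds are deterministic.\footnote{The deletion algorithm of~\cite{Dev02} is a partial line shelling~\cite{Sei86} of a polytope in $\R^{d+1}$. If $P\cup\{\infty\}$ is lifted to a sphere by inverse stereographic projection, then $\infty$ is an ordinary vertex of this polytope, and sites on the convex hull are treated like all others.}
\end{lemma}

Table~\ref{tab:operations} lists the operations that we implement. Those on level III call those on levels I and II.

\begin{table}[t]
\centering
\begin{tabular}{|l|l|}
\hline
\textbf{Operation} & \textbf{Running time}\\ \hline
\textbf{I. Guards} & \\ \hline
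Find a conflict or a closer site & $O(1)$\\ \hline
Repair all guards after an update & $O(k)$\\ \hline
\textbf{II. The search tree} & \\ \hline
List the candidates for a query point & $O(\log n)$\\ \hline
Insert or delete a site & $O(\log^2 n)$ amortized\\ \hline
\textbf{III. The triangulation (randomized version)} & \\ \hline
Conflict query & $O(\log n)$ expected\\ \hline
Insert a site & $O(\log n+k)$ expected amortized\\ \hline
Delete a site & $O(\log n+k\log k)$ expected amortized\\ \hline
\end{tabular}
\caption{The three levels of the data structure.}
\label{tab:operations}
\end{table}

\section{Static guards.}\label{sec:static}

In this section we fix a site $q$. We group the directions at $q$ into a constant number of narrow cones. For each cone we take the largest empty ball through $q$ with its center in that cone, and we cover this ball by a few Delaunay balls.

\subsection{Defining the guards.}

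We describe the balls through $q$ in a linear way that includes halfspaces. For $y=(v,\alpha)\in\R^d\times\R$ and $x\in\R^d$, let
\[
f_x(y)=\alpha|x-q|^2-2\langle v,x-q\rangle
\qquad\text{and}\qquad f_\infty(y)=\alpha .
\]
These functions are linear in $y$. If $v\ne0$, then $\{x\in\R^d:f_x(y)<0\}$ is the open ball through $q$ with center $q+v/\alpha$ when $\alpha>0$, and an open halfspace when $\alpha=0$. So the empty balls through $q$ are described by the polyhedral cone
\[
K_q=\{y : f_s(y)\ge0\text{ for all }s\in(P\setminus\{q\})\cup\{\infty\}\}.
\]
For a simplex $\sigma$ with vertex $q$, let $y_\sigma=(v_\sigma,\alpha_\sigma)\in K_q$ describe $B_\sigma$. Then $\sigma$ conflicts with $p$ if and only if $f_p(y_\sigma)<0$. For a set $W$ of such simplices, $\cone(W)$ denotes the set of nonnegative combinations of their vectors.

\begin{observation}\label{obs:cone}
The cone $K_q$ is pointed. Its extreme rays are spanned by the vectors $y_\sigma$ of the simplices with vertex $q$, and the constraints that are tight at $y_\sigma$ are those of the other vertices of $\sigma$. The two extreme rays of a two-dimensional face belong to adjacent simplices.
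\end{observation}

\begin{proof}
If $y$ and $-y$ lie in $K_q$, then $\alpha=0$ and $\langle v,s-q\rangle=0$ for all sites $s$, so $y=0$. By general position, at most $d$ constraints are tight at a nonzero vector. Hence an extreme ray has exactly $d$ tight constraints, which form a simplex together with $q$. Conversely, the vertices of a simplex determine its ball, so $y_\sigma$ spans an extreme ray. The two rays of a two-dimensional face share $d-1$ tight constraints.
\end{proof}

Divide the boundary of $[-1,1]^d$ into a constant number of $(d-1)$-dimensional boxes of diameter at most $1/5$, called \textbf{patches}. For a patch $F$ consider the linear program
\begin{equation}\label{eq:lp}
\text{minimize }\alpha\quad\text{subject to}\quad (v,\alpha)\in K_q,\quad v\in F .
\end{equation}
It is feasible for large $\alpha$, and $\alpha\ge0$, so it has an optimal solution. By Observation~\ref{obs:cone} and Carath\'eodory's theorem, this solution is a positive combination of at most $d+1$ vectors $y_\sigma$.

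\begin{definition}[Guards]
For every patch $F$, the site $q$ stores at most $d+1$ simplices with vertex $q$, such that some optimal solution of~\eqref{eq:lp} is a combination of their vectors with positive coefficients. These are the \textbf{guards} of $q$ for $F$.
\end{definition}

\subsection{Guards find a conflict or a closer site.}

\begin{lemma}[The Guard Lemma]\label{lem:guard}
Let $p\ne q$ and $z$ be points with $|z-p|\le|z-q|/2$. Then a guard of $q$ conflicts with $p$, or a guard of $q$ has a vertex $s\in P$ with $|z-s|<|z-q|$.
\end{lemma}

\begin{proof}
The assumptions imply $z\ne q$. Write $z=q+tw$, where $t>0$ and $w$ lies in a patch $F$. Let $y=(v,\alpha)$ be the optimal solution of~\eqref{eq:lp} given by the guards for $F$.

\textbf{Case 1: $\alpha\le1/t$.} Since $|w|\ge1$ and $|v-w|\le1/5$, we have
\[
|p-(q+tv)|\le t\,(|w|/2+1/5)<t\,(|w|-1/5)\le t|v| .
\]
This says that $f_p(v,1/t)<0$, and therefore $f_p(y)<0$. By linearity, $f_p(y_\sigma)<0$ for one of the guards $\sigma$.

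\textbf{Case 2: $\alpha>1/t$.} The vector $y'=(w,1/t)$ has a smaller objective value than $y$, and it satisfies $w\in F$ and $f_\infty(y')>0$. If it also satisfied every site constraint that is tight at $y$, then a small step from $y$ towards $y'$ would give a better feasible solution. So some site $s$ has $f_s(y)=0$ and $f_s(y')<0$. The inequality is equivalent to $|z-s|<|z-q|$. All guards satisfy $f_s(y_\sigma)\ge0$, so the equality forces $f_s(y_\sigma)=0$ for every guard for $F$. Thus $s$ is a vertex of these guards.
\end{proof}

Taking $z=p$, and a nearest site for $q$, gives the following. It holds even if $\D(P)$ has $\Theta(n^{\lceil d/2\rceil})$ simplices.

\begin{corollary}\label{cor:cover}
The balls of the guards of $q$ cover the Voronoi cell of $q$, except for $q$ itself. In particular, $O(n)$ Delaunay balls cover $\R^d\setminus P$.
\end{corollary}

\section{Dynamic guards.}\label{sec:dynamic}

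An update may change a few simplices at a site of very high degree, so we cannot afford to solve~\eqref{eq:lp} from scratch. In this section we show that the old guards can stand in for all simplices away from the change.

\begin{lemma}\label{lem:local}
Consider the insertion or deletion of $p$, a site $q\ne p$ and a patch $F$. Let $W$ consist of the following simplices of the new triangulation, as far as they have vertex $q$: the created simplices, the simplices adjacent to them, and the surviving guards of $q$ for $F$. Then $\cone(W)$ contains an optimal solution of the new program~\eqref{eq:lp}.
\end{lemma}

\begin{proof}
Let $K$ be the cone at $q$ for the set of sites without $p$. With $p$ present, the cone is $K\cap\{f_p\ge0\}$. Let $y$ be the old optimal solution given by the guards.

\textbf{Case 1: $p$ is inserted.} The set $\Phi=K\cap\{f_p=0\}$ is a face of the new cone. Its extreme rays belong to simplices with vertex $p$, so $\Phi\subseteq\cone(W)$.

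Suppose that $f_p(y)<0$, and let $y'$ be a new optimal solution. The segment from $y'$ to $y$ meets $\Phi$ in a feasible point. Since the objective value of $y$ is at most that of $y'$, this point is optimal too.

Suppose that $f_p(y)\ge0$. Then $y$ is still optimal. Write $y=y^++y^-$, where $y^+$ is the contribution of the surviving guards and $y^-$ that of the destroyed ones. If no guard is destroyed, we are done. Otherwise $f_p(y^-)<0$, so $\lambda y^++y^-\in\Phi$ for some $\lambda\in(0,1]$. Hence
\[
y=(1-\lambda)y^++(\lambda y^++y^-)\in\cone(W).
\]

\textbf{Case 2: $p$ is deleted.} Let $K^-=K\cap\{f_p\le0\}$. The extreme rays of $K$ with $f_p<0$ belong to created simplices, and by general position none has $f_p=0$. Every other extreme ray of $K^-$ lies in a two-dimensional face of $K$ that has a ray with $f_p<0$. By Observation~\ref{obs:cone}, the second ray of that face belongs to an adjacent simplex. So $K^-\subseteq\cone(W)$.

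The destroyed guards have vertex $p$, so their vectors lie in $K^-$. It follows that $y\in\cone(W)$. Now let $y'$ be a new optimal solution. Either $y'\in K^-$, or $y'$ was feasible before the deletion, in which case $y$ is still optimal.
\end{proof}

\begin{theorem}\label{thm:guards}
After an update with structural change $k$, the guards of all sites can be repaired in $O(k)$ worst-case time.
\end{theorem}

\begin{proof}
Only the $O(k)$ vertices of created and destroyed simplices need attention. One pass over the created simplices and their neighbors collects the sets $W$ of Lemma~\ref{lem:local}, which have total size $O(k)$. For a newly inserted site, let $W$ consist of all its simplices. In every case $\cone(W)$ is contained in the new cone $K_q$. So it remains to solve
\[
\text{minimize }\sum_{\sigma\in W}\lambda_\sigma\alpha_\sigma
\quad\text{subject to}\quad
\sum_{\sigma\in W}\lambda_\sigma v_\sigma\in F,\quad \lambda\ge0 .
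\]
Apart from $\lambda\ge0$, this program has $2d$ constraints. Its dual has $2d$ variables, so its value can be computed in $O(|W|)$ time~\cite{Meg84}.

To obtain a solution, split $W$ evenly into $2d+1$ groups. Some optimal solution has at most $2d$ nonzero variables, so one group can be dropped without changing the value. We find such a group by trying all of them, and repeat until $W$ has constant size. The running times form a geometric series. We then solve the remaining program and apply Carath\'eodory's theorem in constant time.
\end{proof}

\section{A balanced tree without rounding.}\label{sec:tree}

We now turn to the search structure. It stores a dynamic set $S$ of at most $n$ sites, and does not use the triangulation.

De Berg, Conradi, van der Hoog and Rotenberg~\cite{BCHR26} point out that dynamic compressed quadtrees usually rely on rounding or on restricted inputs. They give a quadtree that avoids both, but their nearest neighbor structure loses logarithmic factors. We need $O(\log n)$ query time and can afford slow updates. We therefore use a balanced tree in the style of~\cite{AMNSW98,DGK01}, which we describe in full.

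\subsection{Cells and how to split them.}

\begin{definition}[Cell]
A \textbf{cell} of \textbf{size} $L$ is the closure of a set $Q\setminus N$. Here $Q$ is an axis-parallel box with longest side $L$ and shortest side at least $L/2$. The \textbf{notch} $N\subset Q$ is a possibly empty cube of side $\nu\le L/8$ that shares a corner with $Q$. We also allow $Q$ to be an orthant at the origin, in which case $L=\infty$.
\end{definition}

\begin{lemma}[Packing]\label{lem:packing}
A ball of radius $r$ meets $O((1+r/\lambda)^d)$ interior-disjoint cells of size at least $\lambda$.
\end{lemma}

\begin{proof}
Let $x$ be a point of such a cell in the ball. Consider the cube of side $\lambda/8$ that extends from $x$ towards the center of $Q$ in every coordinate (away from the origin, if $Q$ is an orthant). It lies in $Q$. In some coordinate, $x$ has distance at least $\nu$ from the corner of the notch. Within the cube this distance either grows or stays at least $L/4-L/8\ge\nu$. So the cube lies in the cell, and the claim follows by comparing volumes.
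\end{proof}

Every node $u$ of the tree has a cell, whose size we denote by $|u|$, and a set $S_u$ of sites in that cell. The $2^d$ orthants are the roots. Let $m_0=4(d+2^d)$. A node with at most $m_0$ sites is a leaf. For uniformity, we attach its sites to it as \textbf{site nodes} of size $0$. Every other node is split by one of three rules.

To \emph{refine} a family of axis-parallel cuts to length $\ell$ means to halve every interval between consecutive cuts until its length is at most $\ell$. If all intervals initially have length at least $\ell$, then all sides of the resulting boxes lie in $(\ell/2,\ell]$.

\begin{enumerate}
\item[(A)] If $\nu>L/1024$, cut $Q$ along the sides of the notch and refine to length $\nu$. The boxes outside the notch are the children.
\end{enumerate}

Otherwise we cover $Q$ by $d+2^d$ \emph{zones}. The $j$-th middle zone contains the points whose $j$-th coordinate has distance at least $L/64$ from both ends of its range. The corner zones are the cubes of side $L/64$ at the corners of $Q$. Choose a zone with the most sites.

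\begin{enumerate}
\item[(B)] If it is the $j$-th middle zone, cut $Q$ at the median $j$-th coordinate of the sites in the zone, and refine to length $L/64$. The boxes are the children, and the box containing the notch keeps it.
\item[(C)] If it is the zone at a corner $c$, let $t$ be the median of $\|s-c\|_\infty$ over the sites in the zone. If the notch is at $c$ and $t<8\nu$, raise $t$ to $8\nu$. The part of the cell within the cube $N'$ of side $t$ at $c$ is one child, called a \textbf{shell} at $c$. The other children are obtained by halving $Q$ in every coordinate. The one at $c$ has notch $N'$, and a notch at another corner stays where it is.
\end{enumerate}

An orthant always uses rule (C), with $c$ the origin and all sites in the zone, and is not halved. Sites that tie with a median are distributed so that each side receives at least half of the sites of the zone, rounded down.

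\begin{observation}\label{obs:children}
A split takes $O(|S_u|)$ time and produces $O(1)$ children, all of which are cells. If $|u|$ is finite, every child has size at most $|u|/2$, and every child other than a shell has size more than $2^{-11}|u|$.
\end{observation}

\begin{proof}
Medians are found in linear time. In (A), the children have no notch and their sizes lie in $(\nu/2,\nu]$. In (B), their sizes lie in $(L/128,L/64]$, and $8\nu\le L/128$. In (C), we have $0<t\le L/64$, and a notch inherited by the shell has side at most $t/8$.
\end{proof}

Since finite sizes halve from parent to child, Lemma~\ref{lem:packing} also shows that only $O(1)$ nodes of size $\Theta(r)$ meet a ball of radius $O(r)$.

\subsection{Maintaining and searching the tree.}

We use partial rebuilding~\cite{Ove83}. Let $m(u)$ be the number of sites of $u$ at the time $u$ was built, and let $\gamma=1/(4m_0)$. An update passes along one path from a root to a leaf. We then rebuild the subtree of the highest node $u$ through which more than $\gamma\,m(u)$ updates have passed since it was built. The leaf always qualifies. All nodes of the rebuilt subtree count as new.

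\begin{lemma}\label{lem:height}
The tree has height $O(\log n)$. A subtree on $m$ sites is built in $O(1+m\log n)$ time and then has $O(1+m)$ nodes.
\end{lemma}

\begin{proof}
Call an edge from $u$ to a child \emph{good} if the child received at most $(1-4\gamma)m(u)$ sites when $u$ was built. The chosen zone has at least $4m(u)/m_0>4$ sites, so each side of its median has at least $m(u)/m_0=4\gamma\, m(u)$ of them. Hence all edges from rules (B) and (C) are good, except possibly the edge to a shell for which $t$ was raised. Such a shell is split by rule (A). The children from rule (A) have no notch, so all edges leaving them are good. Thus, apart from edges to site nodes, one of any three consecutive edges is good.

At most $\gamma\,m(u)$ sites enter a child $u'$ during the lifetime of $u$. So $m(u')\le(1+\gamma)m(u)$ always, and $m(u')\le(1-3\gamma)m(u)$ along a good edge. The height bound follows from $(1+\gamma)^2(1-3\gamma)<1$, and it gives the construction time. In a new subtree the nonempty sets $S_u$ form a laminar family in which each set occurs $O(1)$ times, which bounds the number of nodes.
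\end{proof}

Every nonempty node stores one of its sites as a representative.

\begin{lemma}\label{lem:search}
In $O(\log n)$ time we can
\begin{enumerate}
\item[(i)] list the nodes of size more than $\lambda$ that meet a given ball of radius $O(\lambda)$, with their children;
\item[(ii)] compute, for a point $p$ with $\rho=\dist(p,S)>0$, a number $r$ with $\rho\le r\le2\sqrt d\,\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) These nodes are closed under taking ancestors, and by Lemma~\ref{lem:packing} there are $O(1)$ of them at each depth.

(ii) Descend one depth at a time. Among the nonempty children of the current nodes, keep only the $C$ closest to $p$, for a large constant $C$. Either we reach a nearest site, or at some depth its ancestor is dropped. In the second case we keep $C$ nodes within distance $\rho$ of $p$, and by Lemma~\ref{lem:packing} one of them has diameter at most $\rho$. In both cases the closest representative $s$ that we see satisfies $|s-p|\le2\rho$. Return $r=\|s-p\|_1$.
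\end{proof}

For given $p$ and $r$, let $\U(\lambda)$ be the set of nodes that meet $B(p,2r)$, have size at most $\lambda$, and have a parent of size more than $\lambda$. Every site in $B(p,2r)$ belongs to one of them. The set $\U(r)$ may contain many very small nodes, but they occur in only a few places.

\begin{lemma}\label{lem:anchors}
There is a constant $\mu$, depending only on $d$, with the following property. For all $p$, $r$ and $\delta\le2^{-11}$, the nodes of $\U(r)$ of size at most $\delta r$ are covered by $\mu$ axis-parallel cubes of side $2\delta r$.
\end{lemma}

\begin{proof}
By Observation~\ref{obs:children}, such a node is a site node or a shell. The site nodes are children of leaves of size more than $r$, so there are $O(1)$ of them by Lemma~\ref{lem:packing}. A shell at $c$ lies in the cube of side $2\delta r$ centered at $c$. It remains to count the corners $c$.

Say that a node \emph{holds} $c$ if it has size more than $r/2$ and a nonempty notch of side at most $r$ at $c$. A sibling of the shell holds $c$. Let $u$ be a deepest node that holds $c$. We claim that $u$ is a leaf or that $|u|<1024r$. Otherwise $u$ is split by rule (B) or (C). If the rule is not (C) at $c$, then the child that keeps the notch holds $c$. If it is (C) at $c$, then the child with notch $N'$ holds $c$ when $t\le r$, and the new shell holds $c$ when $t>r$. Each case contradicts the choice of $u$.

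The node $u$ determines $c$ and lies within distance $O(r)$ of $p$. By the claim and Lemma~\ref{lem:packing}, the number of such nodes is bounded independently of $\delta$.
\end{proof}

\section{Exact neighbors of nearby points.}\label{sec:probes}

In this section we augment the tree to prove the following theorem. Part (ii) is needed only for the randomized result.

\begin{theorem}\label{thm:candidates}
For every $\xi\in[0,1)^d$ there is a deterministic data structure that stores a set $S$ of at most $n$ sites in $O(1+|S|\log n)$ space, with $O(\log^2n)$ amortized update time. Given $p\notin S$, where $S\ne\emptyset$ and $\rho=\dist(p,S)$, it returns $O(1)$ \textbf{candidates} $(s_i,z_i)\in S\times\R^d$ in $O(\log n)$ worst-case time, such that:
\begin{enumerate}
\item[(i)] For some $i$, we have $|z_i-p|\le\rho/3$, and $s_i$ is a nearest site of $z_i$ in $S$.
\item[(ii)] For fixed updates and fixed $p$, the number of candidates does not depend on $\xi$. If $\xi$ is uniformly random, then every $z_i$ has a probability density bounded by $O(\rho^{-d})$.
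\end{enumerate}
\end{theorem}

The idea is to keep nearest sites ready for a lattice of \emph{probes} around every node. A site can afford to take part in this only at the scales of its $O(\log n)$ ancestors. At the scale of a query we therefore miss the sites in the few tiny cubes of Lemma~\ref{lem:anchors}. We will show that if these sites are nearest to all probes, then an extreme site in one of a constant number of directions is an answer.

We fix the constants
\[
M=2d\mu+2,\qquad h=\frac1{12dM},\qquad \delta=\min\Big\{2^{-11},\ \frac h{28d}\Big\}.
\]

\subsection{A lemma on lattices.}

\begin{lemma}\label{lem:lattice}
Let $\Lambda$ be a translate of $\eta\,\{0,\dots,M\}^d$, and for $z\in\Lambda$ let $s(z)$ be a nearest site. Suppose that all sites $s(z)$ lie in $\mu$ axis-parallel cubes of side $\varepsilon$. Then $\Lambda$ has an interior point $z$ with the following property. If $\|y-z\|_1\le\eta/2$ and $b$ is a nearest site of $y$, then $\|b-s(z)\|_\infty\le2\varepsilon$.
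\end{lemma}

\begin{proof}
Consider a step from $z$ to $z'=z+\eta e_j$. Adding the inequalities $|z-s(z)|^2\le|z-s(z')|^2$ and $|z'-s(z')|^2\le|z'-s(z)|^2$ shows that $s(z')_j\ge s(z)_j$. Call the step \emph{long} if $s(z')_j>s(z)_j+\varepsilon$. The $j$-th coordinates lie in $\mu$ intervals of length $\varepsilon$, so each lattice line has at most $\mu$ long steps. Hence at most $2d\mu(M-1)^{d-1}$ of the $(M-1)^d$ interior points are endpoints of long steps. Let $z$ be an interior point that is not, and let $a=s(z)$.

For a site $b$ define
\[
\varphi_b(y)=|y-b|^2-|y-a|^2=\varphi_b(z)-2\langle y-z,\,b-a\rangle ,
\]
and note that $\varphi_b(z)\ge0$. For each $z'=z\pm\eta e_j$, the step between $z$ and $z'$ is not long, so
\[
\varphi_b(z')\ge\varphi_{s(z')}(z')\ge-2\eta\varepsilon .
\]
Choosing $j$ and the sign to match the largest coordinate of $b-a$ in absolute value gives $\varphi_b(z)\ge2\eta\|b-a\|_\infty-2\eta\varepsilon$. If $b$ is a nearest site of $y$ and $\|y-z\|_1\le\eta/2$, then
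\[
0\ge\varphi_b(y)\ge\varphi_b(z)-\eta\|b-a\|_\infty\ge\eta\|b-a\|_\infty-2\eta\varepsilon . \qedhere
\]
\end{proof}

\subsection{Probes and their alignment.}

\begin{definition}[Directions, probes]
The \textbf{directions} are the vectors $\frac h{4d}(g+\xi)$ with $g\in\Z^d$ and $\|g\|_\infty\le9d/h$. Let $u$ be a node of positive finite size, and let $x_u$ be the lowest corner of its box. The \textbf{probes} of $u$ are the points $x_u+h|u|(g+\xi)$ with $g\in\Z^d$ and $\|g\|_\infty\le5/(h\delta)$.
\end{definition}

For every direction $w$, every nonempty node $u$ stores a site of $S_u$ that maximizes $\langle\cdot,w\rangle$. It is computed from the children in constant time.

Nearby nodes must compare their sites at the \emph{same} probes, but without rounding their lattices are not aligned. We resolve this by letting a new node adopt the probes of the nodes that are already there.

\begin{definition}[Partner]
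Let $u$ be a node of positive finite size. Consider the tree just after the rebuild that creates $u$. A node $u'$ of this tree is a \textbf{partner} of $u$ if $\delta|u|\le|u'|\le|u|/\delta$ and the two cells have distance at most $4|u|/\delta$.
\end{definition}

A node has $O(1)$ partners, including itself, and Lemma~\ref{lem:search}(i) finds them in $O(\log n)$ time. For every probe $z$ of every partner, $u$ stores a copy of $z$ and a binary heap of $S_u$ ordered by distance to $z$. It maintains these heaps as long as it exists, even if the partner disappears.

Every site lies in $O(\log n)$ heaps, which gives the space bound. An update performs $O(\log n)$ heap operations. Heaps are built in linear time, so by Lemma~\ref{lem:height} rebuilding a subtree on $m$ sites takes $O((1+m)\log n)$ time in total. This is $O(\log n)$ for each update that passed through its root. An update is charged by $O(\log n)$ nodes, so the amortized update time is $O(\log^2n)$.

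\subsection{The query.}

Compute $r$ by Lemma~\ref{lem:search}(ii), and then $\U(r)$ and $\U(\delta r)$ by Lemma~\ref{lem:search}(i). Call a node of $\U(r)$ \emph{large} if its size exceeds $\delta r$. There are $O(1)$ large nodes. We return two kinds of candidates.

\begin{enumerate}
\item[1.] For every nonempty heap of every large node, return its minimum together with its probe.
\item[2.] For every $x\in p+\delta r\Z^d$ with $\|x-p\|_\infty\le3r$, let $G_x$ be the set of sites of those nodes in $\U(\delta r)$ that come within $\ell_\infty$-distance $5\delta r$ of $x$. If $G_x$ is nonempty, then for every direction $w$ find a site $b\in G_x$ that maximizes $\langle b,w\rangle$, and return $(b,\,b+rw)$.
\end{enumerate}

There are $O(1)$ pairs $(x,w)$, and each is handled by scanning the maxima stored in the $O(\log n)$ nodes of $\U(\delta r)$. So the query takes $O(\log n)$ time.

\begin{proof}[Proof of Theorem~\ref{thm:candidates}]
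It remains to prove (i) and (ii). Every nearest site of a point in $B(p,\rho/3)$ lies in $B(p,5\rho/3)\subseteq B(p,2r)$. It therefore belongs to a node of $\U(r)$ and to a node of $\U(\delta r)$.

Suppose that there is a large node, and let $u^*$ be an oldest one. It was present when each of the other large nodes was created. All large nodes meet $B(p,2r)$ and have sizes in $(\delta r,r]$, so $u^*$ is a partner of all of them. The probes of $u^*$ include all points of a lattice of spacing $h|u^*|\le hr$ that lie in $B(p,r)$. Choose an integer multiple $\eta\in[hr,2hr]$ of this spacing. Choose a translate $\Lambda$ of $\eta\{0,\dots,M\}^d$ within the lattice whose convex hull contains $p$. This hull has diameter
\[
M\eta\sqrt d\le4dMh\rho=\rho/3,
\]
so it lies in $B(p,\rho/3)$, and every point of $\Lambda$ is a probe of $u^*$. If there is no large node, take $\eta=hr$ and any translate $\Lambda$ whose convex hull contains $p$.

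\textbf{Case 1: some $z\in\Lambda$ has a nearest site in a large node.} That node has a heap for $z$, and this heap gives a candidate as in (i).

\textbf{Case 2: no $z\in\Lambda$ has a nearest site in a large node.} By Lemma~\ref{lem:anchors} we can apply Lemma~\ref{lem:lattice} with $\varepsilon=2\delta r$. Let $z$ be the resulting point and $a=s(z)$. Choose $x$ with $\|x-a\|_\infty\le\delta r$. Then $G_x$ contains all nearest sites of all points $y$ with $\|y-z\|_1\le\eta/2$. Moreover, every $b\in G_x$ satisfies $\|b-a\|_1\le7d\delta r\le\eta/4$.

Since $|z-a|\le4r/3$, some direction $w$ satisfies $\|a+rw-z\|_1\le hr/4\le\eta/4$. Let $(b,y)$ be the candidate for $x$ and $w$, so that $y=b+rw$. Then $\|y-z\|_1\le\eta/2$. Hence $y$ lies in the convex hull of $\Lambda$, and its nearest sites are in $G_x$. For every $s\in G_x$, the choice of $b$ gives
\[
|y-s|^2=|y-b|^2+2r\langle w,b-s\rangle+|b-s|^2\ge|y-b|^2 .
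\]
So $b$ is a nearest site of $y$, and (i) is proved.

For (ii), note that the tree, its representatives, the number $r$ and the sets $G_x$ do not depend on $\xi$. A probe of the first kind of candidate is uniformly distributed in a cube of side at least $h\delta^2r$. For the second kind, the map $w\mapsto b(w)+rw$ is piecewise a scaling by $r$ followed by a translation. It is injective, because $\langle b(w)-b(w'),w-w'\rangle\ge0$ for any two maximizers. Since $w$ is uniform in a cube of side $h/(4d)$, the image has density at most $(4d/(hr))^d$. As $r\ge\rho$, both densities are $O(\rho^{-d})$.
\end{proof}

\section{Sampling and walking.}\label{sec:walk}

We can now assemble the data structure. We store $\D(P)$, the guards of all sites, and the structure of Theorem~\ref{thm:candidates} for a subset $S\subseteq P$. An insertion starts with a conflict query. A deletion starts from a guard of the deleted site, which we look up in a lexicographically ordered search tree. In both cases we then apply Lemma~\ref{lem:repair} and Theorem~\ref{thm:guards}, and update $S$.

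\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Take $S=P$ and $\xi=0$. For a query $p\notin P$, let $(s,z)$ be a candidate as in Theorem~\ref{thm:candidates}(i). Then $|z-s|\ge2\rho/3\ge2|z-p|$, and no site is closer to $z$ than $s$. By Lemma~\ref{lem:guard}, a guard of $s$ conflicts with $p$. So it suffices to test the guards of all candidates.
\end{proof}

\subsection{The randomized structure.}

We keep a number $N$ with $N/2\le n\le2N$. Each site joins $S$ independently with probability $\pi=\Theta(1/\log N)$ when it is inserted, and $\xi$ is uniformly random. When $n$ leaves its range, we reset $N$ to $n$, draw $S$ and $\xi$ again, and rebuild the search structure.

A candidate $(s,z)$ for a query $p\notin P$ defines a \textbf{walk} on the sites of $P$. It starts at $q=s$ with target $z$ and repeats three steps.

\begin{enumerate}
\item If a guard of $q$ conflicts with $p$, return it.
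\item If $|z-p|>|z-q|/2$, make $p$ the target from now on.
\item Move $q$ to the site closest to the target among the vertices of its guards.
\end{enumerate}

A move takes constant time. By Lemma~\ref{lem:guard}, applied with the current target in the role of $z$, it gets strictly closer to that target. We run the walks of all candidates in turns, one move at a time, until one of them returns. If $S$ is empty, we use a single walk from an arbitrary site with target $p$.

For a point $y$, let $R(y)$ be the number of sites of $P$ that are strictly closer to $y$ than every site of $S$.

\begin{lemma}\label{lem:moves}
The walk of a candidate $(s,z)$ as in Theorem~\ref{thm:candidates}(i) makes at most $R(z)+R(p)$ moves.
\end{lemma}

\begin{proof}
The moves towards $z$ reach distinct sites that are closer to $z$ than $s$, so there are at most $R(z)$ of them. When the target changes, we have $|q-p|\le|q-z|+|z-p|<3|z-p|\le\rho$. All later moves therefore reach distinct sites counted by $R(p)$.
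\end{proof}

For a fixed point $y$, the number $R(y)$ is dominated by a geometric random variable, so $\mathbb E\,R(y)\le1/\pi$. The point $z$ depends on the sample, however. This is why we need the random shift $\xi$.

\begin{lemma}\label{lem:query}
A conflict query takes $O(\log n)$ expected time.
\end{lemma}

\begin{proof}
If $S$ is empty, the walk makes at most $R(p)$ moves. Since $\mathbb E\,R(p)\le1/\pi$, by Lemma~\ref{lem:moves} it suffices to bound the expectation of
\[
T=\sum_{i\,:\,|z_i-p|\le\rho/3}R(z_i),
\]
where $T=0$ if $S$ is empty. First fix all sampling decisions, past and present, and average over $\xi$. Theorem~\ref{thm:candidates}(ii) gives\footnote{Random bits suffice. As a function of $\xi$, the value $T=O(n)$ is constant on the cells of an arrangement of $O(n^3)$ hyperplanes and spheres. Each of these crosses an $O(N^{-4})$ fraction of the cubes of a grid of spacing $\Theta(N^{-4})$. Drawing $\xi$ from this grid changes the expectation of $T$ by $O(1)$.}
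\begin{equation}\label{eq:average}
\mathbb E_\xi\,T=O\Big(\rho^{-d}\int_{B(p,\rho/3)}R(y)\,dy\Big).
\end{equation}
The right-hand side depends only on the current sample.

Order $P$ by distance from $p$, and condition on the event that the $j$-th site is the first one in $S$. This fixes $\rho$, and the later sites are still sampled independently. For a fixed $y$, the first $j-1$ sites contribute less than $j$ to $R(y)$, and the later sites contribute at most $1/\pi$ in expectation. So the conditional expectation of~\eqref{eq:average} is $O(j+1/\pi)$. The event has probability $\pi(1-\pi)^{j-1}$. Summing over $j$ gives $\mathbb E\,T=O(1/\pi)=O(\log n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
An update affects $S$ with probability $\pi$, so its expected amortized cost in the search structure is $O(\pi\log^2n)=O(\log n)$. A reset of $N$ takes $O(n\log n)$ expected time and happens only after $\Omega(n)$ updates. Lemma~\ref{lem:query}, Lemma~\ref{lem:repair} and Theorem~\ref{thm:guards} bound the remaining work. The guards take $O(n)$ space, and the search structure takes $O(\pi n\log n)=O(n)$ expected space.
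\end{proof}

\subsection{Optimality.}

An algorithm that stores the simplices needs $\Omega(k)$ time for an update. A standard counting argument shows that the other term is necessary as well.

\begin{theorem}\label{thm:lower}
For no $d\ge2$ can an algorithm on a real RAM without rounding perform insertions in $o(\log n)+O(k)$ expected amortized time.
\end{theorem}

\begin{proof}
Insert $n$ independent uniform points of a ball. The triangulation of the first $i$ points has expected size $O(i)$~\cite{Dwy91}. By symmetry, the $i$-th insertion creates $O(1)$ simplices in expectation, so the total structural change is $O(n)$ in expectation.

Label the sites by their insertion times. Given the set of sites, all $n!$ labelings are equally likely. An automorphism of the triangulation is determined by the image of one ordered simplex, so only $n^{O(1)}$ labelings give the same labeled triangulation. For fixed random choices of the algorithm, this output is determined by the outcomes of the comparisons. Hence $\Omega(n\log n)$ comparisons are needed in expectation.
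\end{proof}

\section{Applications.}\label{sec:applications}

\subsubsection*{Construction in any order.}

Many applications cannot shuffle their input. In adaptive interpolation, for example, each point is chosen after inspecting the current triangulation. By Theorem~\ref{thm:main}, any sequence of $n$ insertions that creates $K$ simplices in total takes $O(n\log n+K)$ expected time, or $O(n\log^2n+K)$ time deterministically. Neither bound depends on the spread of the points or on the triangulations of random subsets.

\subsubsection*{Natural neighbors and point location.}

The natural neighbors of a point $p$ are the vertices of the simplices that conflict with it. If there are $k$ such simplices, one conflict query and a search along adjacencies list them in $O(\log n+k)$ time. If $p$ lies in the convex hull, they include the simplex that contains $p$. By Corollary~\ref{cor:cover}, their vertices include the exact nearest site of $p$.

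\subsubsection*{Subgraphs of the Delaunay graph.}

The Euclidean minimum spanning tree is a subgraph of the Delaunay graph, and an update changes $O(k)$ Delaunay edges. The minimum spanning forest of a graph can be maintained in $O(\log^4n)$ amortized time per edge update~\cite{HLT01}. So the exact Euclidean minimum spanning tree in $\R^d$ can be maintained deterministically in $O(k\log^4n)$ amortized time per update.

Finally, join every site to the vertices of its guards. This gives a directed subgraph of the Delaunay graph with constant out-degree. No simplex conflicts with a site, so Lemma~\ref{lem:guard} with $z=p\in P$ shows that greedy routing in this subgraph always reaches its destination.

\appendix

\section{Relation to earlier techniques.}\label{sec:credit}

The optimum of~\eqref{eq:lp} is a directional version of the poles of Amenta and Bern~\cite{AB99}. Arya and Mount~\cite{AM93} and Clarkson~\cite{Cla94} find approximate nearest neighbors by walking in a sparse graph, and Clarkson chooses its edges by approximating each Voronoi cell with few halfspaces. The guards play a similar role. In addition they certify an exact conflict when the walk stops, and they can be repaired from the changed simplices and their neighbors.

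Starting a walk at a nearby sample point is the idea behind jump-and-walk~\cite{MSZ99} and the Delaunay hierarchy~\cite{Dev02b}. Unlike the hierarchy, we do not triangulate the sample, because the changes to that triangulation are not bounded in terms of $k$.

The tree of Section~\ref{sec:tree} adapts the shrinking step of BBD-trees~\cite{AMNSW98} and the corner cuts of BAR-trees~\cite{DGK01}. The map $w\mapsto b(w)+rw$ in Section~\ref{sec:probes} is an instance of Minty's parametrization of monotone operators~\cite{Min62}.

Miller and Sheehy~\cite{MS14} also use a structure for approximate proximity to obtain an exact, output-sensitive Delaunay algorithm. They solve the static problem, in $O(f\log n\log\Delta)$ time for output size $f$ and spread $\Delta$.

\end{document}
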